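# Partially hyperbolic diffeomorphisms of 3-manifolds with smooth invariant bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the partially hyperbolic diffeomorphisms of closed 3-manifolds whose invariant bundles are smooth, up to smooth conjugacy, finite covers and iterates. We make no assumption on exponents, volume or recurrence. This answers a question of Carrasco, Pujals and Rodriguez-Hertz. The classification follows from two results which extend Ghys's rigidity theorems from Anosov flows to partially hyperbolic diffeomorphisms. If only $E^s$ and $E^u$ are assumed smooth, the map is algebraic unless it has a torus tangent to $E^s\oplus E^u$. If only $E^{cs}$ and $E^{cu}$ are assumed smooth, Pujals's classification conjecture holds in the smooth category.

## 1. Introduction

Throughout, *smooth* means $C^\infty$, $M$ is a closed connected 3-manifold, and $f$ is a smooth partially hyperbolic diffeomorphism of $M$ with splitting $E^s\oplus E^c\oplus E^u$. We write $E^{cs},E^{cu},E^{su}$ for the sums of two bundles. An *$su$-torus* is an embedded torus tangent to $E^{su}$.

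### Previous results

Ghys classified three-dimensional Anosov flows with smooth strong bundles [G1] and with smooth weak bundles [G2, G3]. For diffeomorphisms, Pujals conjectured that the transitive examples are modelled on toral automorphisms, skew products and Anosov flows. This is false in general [BGP]. Fenley and Potrie [FP] have obtained a corrected topological classification for chain-transitive maps.

Smooth classifications were known under the following hypotheses.

- Carrasco, Pujals and Rodriguez-Hertz [CPR] assume three smooth bundles and constant exponents, together with transitivity or analyticity when the center is neutral. Allout and Moghaddamfar [AM] need only constant exponents in a $C^1$ frame.
- Mion-Mouton [M] assumes that the three bundles are smooth, that $E^{su}$ is contact, and that every point is non-wandering.
- Leguil, Xu and Zhang [LXZ] assume that $f$ preserves volume, that $E^s,E^u$ are $C^{1+\mathrm{Lip}}$, and that the center foliation is absolutely continuous. For volume-preserving $f$ they also show that a Lipschitz $E^{su}$ is integrable or contact, and they classify the contact case.

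Question 2 of [CPR], restated as Question 1 of [LXZ], asks for a classification assuming only that the bundles are smooth.

### New results

Let $G=\widetilde{SL}(2,\mathbb R)$, with diagonal subgroup $(a^t)$. An *algebraic contact Anosov flow* is the right action of $(a^t)$ on a closed manifold $\Gamma\backslash G$. Here $\Gamma$ is a cocompact lattice acting by $x\mapsto\gamma x a^{\chi(\gamma)}$ for some homomorphism $\chi:\Gamma\to\mathbb R$. Ghys [G1] proved that, up to smooth conjugacy and constant rescaling of time, these are the only Anosov flows in dimension three whose strong bundles are smooth with contact sum.

**Theorem A.** *Suppose $E^s,E^c,E^u$ are smooth. Up to a finite cover and an iterate, $f$ is smoothly conjugate to one of the following:*

1. *a hyperbolic automorphism of $\mathbb T^3$;*
2. *an affine map of a Heisenberg nilmanifold;*
3. *a time-$t$ map of an algebraic contact Anosov flow;*
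4. *a product $A\times g$ on $\mathbb T^2\times S^1$, with $A$ a hyperbolic automorphism and $g$ a circle diffeomorphism;*
5. *a map $(z,t)\mapsto(z,g(t))$ on the mapping torus of a hyperbolic automorphism of $\mathbb T^2$, where $g$ is a diffeomorphism of $\mathbb R$ without fixed points and $g(t+1)=g(t)+1$.*

Conversely, each family contains partially hyperbolic maps with smooth bundles. In (4) and (5) it suffices that the derivative of $g$ be dominated.

**Theorem B.** *Suppose only that $E^s$ and $E^u$ are smooth. Up to a finite cover and an iterate, either $f$ has an $su$-torus, or $f$ is smoothly conjugate to a map of type (1), (2) or (3).*

An orientable manifold with an $su$-torus is the mapping torus of $\pm\mathrm{Id}$ or of a hyperbolic automorphism of $\mathbb T^2$ [RRU1]. This gives the following consequence.

**Corollary.** *Suppose $E^s,E^u$ are smooth. Suppose also that $f$ is accessible, or that $M$ is not finitely covered by $\mathbb T^3$ or by the mapping torus of a hyperbolic automorphism. Then $f$ is of type (1), (2) or (3), up to a finite cover and an iterate. In particular, $E^c$ is smooth and $f$ preserves a smooth volume.*

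For the third theorem, identify the universal cover of $\mathbb{RP}^1$ with $\mathbb R$, so that rotations lift to translations and the deck group is $\mathbb Z$. Then $G$ acts on $\mathbb R$. For an increasing homeomorphism $\alpha$ with $\alpha(\eta+1)=\alpha(\eta)+1$, put
$$\Omega_\alpha=\{(\xi,\eta):\alpha(\eta)<\xi<\alpha(\eta)+1\}.$$
Following [G2], an Anosov flow is *quasi-Fuchsian* if its orbit space, with the action of $\pi_1(M)$, is smoothly isomorphic to $\Omega_\alpha$ with an action $(\rho_u,\rho_s)$. Here $\rho_u,\rho_s$ embed $\pi_1(M)$ as cocompact lattices in $G$, and $\alpha\rho_s=\rho_u\alpha$. These data determine the flow up to smooth orbit equivalence (Lemma 5).

**Theorem C.** *Suppose only that $E^{cs}$ and $E^{cu}$ are smooth. Up to a finite cover and an iterate, $f$ is smoothly conjugate to one of the following:*

- **(C1)** *$x\mapsto Ax+\tau(x)e_c$ on $\mathbb T^3$, where $A$ is hyperbolic with three distinct positive eigenvalues, $e_c$ is its middle eigenvector, and $\tau$ is smooth;*
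- **(C2)** *a map of a circle bundle over $\mathbb T^2$ that covers a hyperbolic automorphism and has the fibres as center leaves;*
- **(C3)** *$x\mapsto\varphi_{\tau(x)}(x)$, where $\tau>0$ is smooth and $\varphi$ is a quasi-Fuchsian flow or the suspension of a hyperbolic automorphism of $\mathbb T^2$.*

### Sharpness

The exception in Theorem B is necessary, and we do not classify maps with an $su$-torus and non-smooth center. Also, in contrast with the conservative case, no finite regularity of the three bundles forces them to be smooth. One example shows both facts.

Let $A$ be a hyperbolic automorphism of $\mathbb T^2$ with $Ae_u=\mu e_u$, $\mu>1$. Fix $k\ge2$ and put $\nu=\mu^{1/k}$. Consider
$$f(z,t)=(Az+v(t)e_u,\ g(t)),$$
where $\mu^{-1}<g'\le\nu$, and where $g(t)=\nu t$ and $v(t)=t^k$ near $0$. The bundles $E^s,E^u$ are linear. The center is spanned by $\partial_t+we_u$, where
$$w=-\sum_{n\ge0}\mu^{-n-1}(v\circ g^n)',\qquad \mu w+v'=g'\cdot(w\circ g).$$
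The series converges in $C^{k-2}$. Comparing Taylor coefficients of order $k-1$ at $0$ shows that $w\notin C^{k-1}$.

### Method

The main step (Lemma 3) shows that holonomies between unstable leaves are projective. It adapts the Schwarzian derivative argument of [G3], using Ruelle's inequality and domination in place of the flow structure. Elsewhere, finiteness of the total volume replaces conservativity. Theorem C is proved in §5, Theorem B in §§6–7, and Theorem A in §8.

## 2. Preliminaries

After passing to a finite cover and an iterate, the three bundles are oriented and $f$ preserves their orientations. Let $\Gamma=\pi_1(M)$, and let $\hat\Gamma$ be the group of all lifts to $\tilde M$ of iterates of $f$.

For $n\in\mathbb Z$, let $s_n,c_n,u_n$ be the norms of $Df^n$ on the three bundles, and let $J_n\asymp s_nc_nu_n$ be its Jacobian. There is $\kappa<1$ such that
$$s_n,\quad u_n^{-1},\quad s_n/c_n,\quad c_n/u_n\ \le\ C\kappa^n\qquad(n\ge0).$$
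Since $\int J_n=\operatorname{vol}M$, the Borel–Cantelli lemma gives
$$J_n(x)\le n^2\quad\text{for a.e. }x\text{ and all large }|n|.\tag{2.1}$$

We identify $E^c$ with $TM/E^{su}$. An invariant section $k$ of $(E^{s*})^{\otimes i}\otimes(E^{u*})^{\otimes j}\otimes(E^c)^{\otimes l}$ satisfies
$$|k(x)|\asymp (s_n^iu_n^jc_n^{-l})(x)\,|k(f^nx)|.\tag{2.2}$$
In particular, bounded invariant sections of $\operatorname{Hom}(E^s,E^c)$, of $\operatorname{Hom}(E^u,E^c)$, and of positive powers of $E^{s*}$ or $E^{u*}$ vanish.

We use the standard affine parametrizations $\Phi_x:\mathbb R\to W^u(x)$; see [KK]. They are smooth diffeomorphisms, depending continuously on $x$ together with all their derivatives. They satisfy $\Phi_x(0)=x$, and $\Phi_x'(0)$ is the positive unit vector. Moreover
$$f\Phi_x(t)=\Phi_{fx}(u_1(x)t),$$
and $\Phi_y^{-1}\Phi_x$ is affine for $y\in W^u(x)$. Stable leaves have the same structure.

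**Lemma 1.** *The arc $\Phi_x([0,t])$ has length at most $(2+|t|)^C$. Suppose a linear transport on one of the three bundles is given along the unstable leaves in an invariant set. Assume that it commutes with $Df$, and that its norm is bounded above and below on arcs of length at most $1$. Then its norm on an arc of length $\ell$ lies between $(2+\ell)^{-C}$ and $(2+\ell)^C$. The same holds for stable leaves.*

*Proof.* Apply $f^{-n}$, with $n=O(\log(2+|t|))$ or $n=O(\log(2+\ell))$, to make the arc short. Each iterate changes lengths and norms by a bounded factor. ∎

## 3. The curvature of $E^{su}$

In this section $E^s$ and $E^u$ are smooth, with unit vector fields $X_s,X_u$ and flows $\varphi^s,\varphi^u$. The Lie bracket defines a smooth invariant section $h$ of
$$L=E^{s*}\otimes E^{u*}\otimes TM/E^{su}.$$

**Proposition 2.** *The compact invariant set $\Lambda=\{h=0\}$ is saturated by stable and unstable leaves. It is a lamination by smooth surfaces tangent to $E^{su}$, and it has smooth lamination charts.*

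*Proof.* Suppose $f$ acts on a smooth line bundle with multiplier $e^\phi$ in a smooth frame. The connection form $\sum_{n\ge0}d(\phi\circ f^n)|_{E^s}$ defines an invariant connection $\nabla$ along stable leaves. The series converges uniformly, with all derivatives along those leaves. On $E^s$ this is the connection given by the affine parameters, since the difference of the two is a bounded invariant section of $E^{s*}$.

Thus $\nabla h$ and $\nabla^2h$ are continuous and invariant. By (2.2),
$$|\nabla^2h|\le Cs_n^3u_n/c_n\le CJ_n(s_n/c_n)^2.$$
By (2.1) and continuity, $\nabla^2h=0$. So, in a parallel frame, $h$ is an affine function on each stable leaf.

Suppose the open set $U=\{\nabla h\ne0\}$ is nonempty. It is saturated by stable leaves, and each of these contains exactly one zero of $h$. Hence $\Sigma=U\cap\{h=0\}$ is a nonempty invariant smooth surface transverse to $E^s$.

Give $\Sigma$ the area form $\iota_{X_s}\mathrm{vol}$. The map $(x,t)\mapsto\varphi^s_t(x)$ is injective on $\Sigma\times[0,1]$, with Jacobian bounded below. Therefore $\Sigma$ has finite area.

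The Jacobian of $f^n|_\Sigma$ is comparable to $c_nu_n$. As in (2.1), $c_nu_n\le n^2$ for large $n$ at almost every point of $\Sigma$. At such a point,
$$|\nabla h|\le Cs_n^2u_n/c_n=C\,c_nu_n\,(s_n/c_n)^2\longrightarrow0,$$
a contradiction. So $h$ is parallel along stable leaves. The same argument for $f^{-1}$ shows that $\Lambda$ is saturated by both foliations.

Along an orbit of $X_u$ in $\Lambda$ we have $[X_u,X_s]\in E^{su}$, so $D\varphi^u_t$ preserves $E^{su}$ there. If $z$ ranges over a short smooth transversal to $E^{su}$, then $(t,t',z)\mapsto\varphi^u_t\varphi^s_{t'}(z)$ is a lamination chart. ∎

Theorem B therefore reduces to two cases: $\Lambda=\emptyset$, treated in §6, and $\Lambda\neq\emptyset$ without compact leaves, treated in §7. Indeed, a compact leaf is oriented and carries a line field, so it is an $su$-torus.

## 4. Projective holonomy

We treat two settings together.

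**(W)** The bundles $E^{cs},E^{cu}$ are smooth. The Frobenius tensor of $E^{cs}$ is invariant, hence bounded by $Cs_nc_n/u_n$ for all $n\geq 0$, hence zero. By symmetry, both bundles integrate to smooth invariant foliations $W^{cs},W^{cu}$. For a stable or center arc $\sigma$ from $x$ to $y$, let $\mathrm{hol}_\sigma:W^u(x)\to W^u(y)$ be the holonomy germ of $W^{cs}$.

**(S)** The bundles $E^s,E^u$ are smooth. For a stable arc $\sigma\subset\Lambda$, let $\mathrm{hol}_\sigma$ be the holonomy germ of the stable foliation inside the leaf of $\Lambda$, again between unstable leaves.

Write $g=\Phi_y^{-1}\circ\mathrm{hol}_\sigma\circ\Phi_x$. Let $\mathcal N(\sigma)=g''(0)/g'(0)$, and let $\mathcal S(\sigma)$ be the Schwarzian derivative of $g$ at $0$.

**Lemma 3.** *In both settings all the germs $g$ are projective. In (W), those along center arcs are affine.*

*Proof.* For arcs of length at most $1$, the quantities $\log g'(0)$, $\mathcal N$ and $\mathcal S$ are uniformly bounded. Cut such an arc $\sigma$ into arcs $\sigma_j$ with initial points $x_j$, so that each $f^{-n}\sigma_j$ has length at most $1$. Since $f$ is linear in the affine parameters, the chain rules for $\mathcal N$ and $\mathcal S$ give
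$$|\mathcal N(\sigma)|\le C\sum_ju_{-n}(x_j),\qquad|\mathcal S(\sigma)|\le C\sum_ju_{-n}(x_j)^2.\tag{4.1}$$

*Stable arcs.* Fix a small $\varepsilon>0$ and let $\sigma$ have length at most $\varepsilon$. Cut it so that every $f^{-n}\sigma_j$ has length $\varepsilon$, except that the last may be shorter.

Two of the points $f^{-n}x_j$ bound a stable arc of length at least $\varepsilon$, whose $n$-th image has length at most $\varepsilon$. Some intermediate image therefore has length in $[\varepsilon/C,\varepsilon]$. So these points are $(n+1,\varepsilon')$-separated for a fixed $\varepsilon'>0$.

Apply the variational principle to the potential $-2\log u_1$. For an ergodic measure $\mu$ with center and unstable exponents $\lambda_c,\lambda_u$, Ruelle's inequality gives $h_\mu(f)\le\lambda_u+\max(\lambda_c,0)$. Hence
$$\limsup_n\frac1n\log\sum_ju_{-n}(x_j)^2\le\sup_\mu\big(h_\mu(f)-2\lambda_u\big)\le\log\kappa<0.$$
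Thus $\mathcal S(\sigma)=0$. By concatenation this holds for all stable arcs.

*Center arcs.* Cut $\sigma$ so that all the $f^{-n}\sigma_j$ but the last have length $1$. The function $u_{-n}$ varies by a bounded factor on $\sigma_j$. Indeed, the ratio of two of its values is a ratio of holonomy derivatives along a subarc of $\sigma_j$ and along its image under $f^{-n}$. So (4.1) gives
$$|\mathcal N(\sigma)|\le C\int_\sigma c_{-n}u_{-n}+C\kappa^n\le C\kappa^n\Big(1+\int_\sigma J_{-n}\Big).$$
Average over all center arcs of a given length, using the smoothness of the center foliation. The average is $O(\kappa^n)$ for every $n$. By continuity, $\mathcal N(\sigma)=0$ for every center arc.

These conclusions apply at every point of the domain of a germ. So center holonomies in (W) are affine, and stable holonomies in (S) are projective. Finally, in (W) every path in a $cs$-leaf is leafwise homotopic to a concatenation of stable and center arcs. Hence every $cs$-holonomy has zero Schwarzian derivative at every point. ∎

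Let $X=\tilde M$ in (W), and let $X$ be the universal cover of a leaf of $\Lambda$ in (S). Lemma 3 gives a transverse projective structure, with developing map
$$\xi:X\to\mathbb R=\widetilde{\mathbb{RP}^1}.$$
This is a smooth submersion, increasing along unstable leaves and unique up to $G$. Call the components of its level sets *$\xi$-leaves*. They are the $cs$-leaves in (W) and the stable leaves in (S).

The map $\xi\circ\Phi_x$ is a projective immersion of the whole affine line. It is therefore a diffeomorphism onto an interval $(a(x),a(x)+1)$. The function $a$ is continuous, being determined by the 2-jet of this map at $0$. It is constant on unstable leaves, and it takes the same value at the two ends of $\sigma$ exactly when $\mathrm{hol}_\sigma$ is affine.

Exchanging $s$ and $u$ gives a submersion $\eta$ and a function $b$. They have the following property.

> $(*)$ The function $a$ is constant on each $\eta$-leaf, and $\xi$ maps that leaf onto $(a,a+1)$ with connected fibres. The function $b$ is constant on each $\xi$-leaf, and $\eta$ maps that leaf onto $(b,b+1)$ with connected fibres.

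The fibres are connected because sliding along unstable leaves retracts an $\eta$-leaf onto any one of its $\xi$-fibres.

The next lemma parallels the product/skew dichotomy of Barbot and Fenley for $\mathbb R$-covered Anosov flows.

**Lemma 4.** *The submersion $\pi=(\xi,\eta)$ has connected fibres. For its image $\Omega$, one of the following holds.*

- **Product type:** *$a$ and $b$ are constant, and $\Omega$ is a product of two affine lines.*
- **Skew type:** *after possibly reversing $\eta$, we have $a=\alpha\circ\eta$ and $\Omega=\Omega_\alpha$, where $\alpha$ is an increasing homeomorphism of $\mathbb R$ commuting with the unit translation.*

*Proof.* We first show that the space of $\eta$-leaves is Hausdorff. Suppose leaves $L_n$ converge to both $L$ and $L'$. Then $\eta$ and $a$ take the same values on $L$ and $L'$. Choose $t\in(a,a+1)$, and $\xi$-leaves $F,F'$ at level $t$ that meet $L,L'$ respectively. Both meet $L_n$ for large $n$, so $F=F'$ by $(*)$. Applying $(*)$ to $F$ gives $L=L'$.

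Now $\eta$ induces a local homeomorphism from a connected Hausdorff 1-manifold to $\mathbb R$, which must be injective. So the level sets of $\eta$ are connected, and likewise those of $\xi$. By $(*)$, the fibres of $\pi$ are connected. Moreover $a=\alpha\circ\eta$ and $b=\beta\circ\xi$ for continuous functions $\alpha$ on $I=\eta(X)$ and $\beta$ on $\xi(X)$. The two descriptions of a vertical slice of $\Omega$ give
$$\alpha^{-1}\big((t-1,t)\big)=(\beta(t),\beta(t)+1)\tag{4.2}$$
whenever the left side is nonempty.

If $\alpha$ is constant, we have product type. Suppose it is not. Since all the sets (4.2) are connected, $\alpha$ is monotone. We may assume it is nondecreasing.

Let $I_1$ be the interior of $\alpha(I)$. For $t\in I_1$ we have $\min\alpha^{-1}(t)=\beta(t)+1$. Continuity of $\beta$ then forces $\alpha^{-1}(t)$ to be a single point.

If $\inf I_1$ were finite, then for $t$ slightly above it the interval (4.2) would have a fixed left endpoint and a varying right endpoint. This is impossible, since its length is $1$. The same argument with $\alpha^{-1}((t,t+1))$ gives $\sup I_1=\infty$. So $\alpha:I\to\mathbb R$ is a homeomorphism. By (4.2), $\alpha^{-1}(t+1)=\alpha^{-1}(t)+1$, and hence $I=\mathbb R$. ∎

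In product type we take $\xi,\eta$ to be affine coordinates, so that $\Omega=\mathbb R^2$.

## 5. Proof of Theorem C

We are in setting (W). The fibres of $\pi:\tilde M\to\Omega$ are the center leaves. Sliding along stable and unstable leaves shows that they are all homeomorphic. They are not circles, since a circle bundle over a disc is not simply connected. Thus the unit-speed center flow $\varphi$ makes $\tilde M$ a principal $\mathbb R$-bundle over $\Omega$. In particular, $M$ is aspherical.

The group $\hat\Gamma$ acts on $\Omega$ through a homomorphism $\rho=(\rho_u,\rho_s)$ to $G\times G$. Let $K=\ker\rho|_\Gamma$. We use three facts.

**(i)** Neither $\rho_u(\Gamma)$ nor $\rho_s(\Gamma)$ preserves a nonempty closed discrete subset of its leaf space. Such a set would give a compact leaf. But invariant foliations tangent to $E^{cs}$ or $E^{cu}$ have no compact leaves [RRU2].

**(ii)** If $q\in\Omega$ is fixed by a nontrivial element of $\Gamma$, then $\Gamma q$ is discrete. Indeed, the corresponding center leaf in $M$ is a circle.

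**(iii)** If $K\ne1$, then $\Omega/\rho(\Gamma)$ is a torus, $M$ is a circle bundle over it, and $\rho(\Gamma)\cong\mathbb Z^2$. Indeed, $\tilde M/K\to\Omega$ is then a circle bundle. So the torsion-free group $\rho(\Gamma)$ acts properly and cocompactly on $\Omega$. The quotient is a closed oriented surface with a line field.

We also need a classical averaging argument, which goes back to Gromov.

**Lemma 5.** *Let $N\to\Omega$ be a smooth principal $\mathbb R$-bundle with flow $\psi$. Suppose $\Gamma$ acts freely and properly on $N$, commuting with $\psi$ and covering $\rho$. Then there is a $\Gamma$-equivariant diffeomorphism $\tilde M\to N$ over $\Omega$.*

*Proof.* The fibres are affine lines, so a partition of unity gives a smooth equivariant map $k:\tilde M\to N$ over $\Omega$. Write $k(\varphi_tx)=\psi_{r(x,t)}k(x)$, where $r$ is a cocycle over the flow on $M$. The map $k$ is proper, so for some large $T$ we have $|r(x,T)|\ge1$ for all $x$. Put
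$$k'(x)=\psi_{\bar r(x)}k(x),\qquad \bar r(x)=\frac1T\int_0^Tr(x,t)\,dt.$$
The derivative of $k'$ along the fibres is $r(x,T)/T$. Hence $k'$ is a diffeomorphism. ∎

### Skew type

Call a subgroup of $G$ *elementary* if it preserves a point of $\mathbb H^2$, a point of $\mathbb{RP}^1$, or a pair of points of $\mathbb{RP}^1$.

The group $\rho_u(\Gamma)$ is not elementary. The last two possibilities contradict (i). In the first, we may assume that it consists of translations. Then $\xi-a$ descends to a continuous function on $M$ with image $(0,1)$, contradicting compactness.

Abelian subgroups are elementary, so $K=1$ by (iii). Since $\alpha\rho_s=\rho_u\alpha$, both representations are faithful on $\Gamma$.

The normalizer of a proper nonzero subalgebra of $\mathfrak{sl}_2$ is elementary. Hence $\rho_u(\Gamma)$ is discrete or dense. Suppose it is dense. It then contains a hyperbolic element with fixed points in $\mathbb R$, and two consecutive fixed points determine a fixed point in $\Omega$. Since $G$ acts transitively on $\{(\xi,a):a<\xi<a+1\}$, this point has a dense $\Gamma$-orbit, contradicting (ii).

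So $\rho_u(\Gamma)$ is discrete. The 3-manifold $\rho_u(\Gamma)\backslash G$ is homotopy equivalent to $M$, hence compact. The same holds for $\rho_s$.

Next we show that $\varphi$ is Anosov. Fix an increasing projective embedding $\iota$ of the affine line in $\mathbb R$, and define $\Psi:\tilde M\to G$ by $\xi\circ\Phi_x=\Psi(x)\circ\iota$. This map is continuous and $\Gamma$-equivariant, hence proper.

Let $m_u(x,t)$ be the derivative of $\varphi_t$ on $TM/E^{cs}\cong E^u$. By Lemma 3, $\Psi(\varphi_tx)^{-1}\Psi(x)$ is the dilation by $m_u(x,t)$ in the chart $\iota$. Properness gives $|\log m_u(x,t)|\to\infty$ uniformly as $t\to\infty$. By connectedness, $TM/E^{cs}$ is uniformly expanded or uniformly contracted. The same holds for $TM/E^{cu}$. The two behaviours are opposite, since $\varphi_t$ preserves the total volume. So the linear Poincaré flow is hyperbolic, and $\varphi$ is a quasi-Fuchsian Anosov flow.

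The normalizer of the lattice $\rho_u(\Gamma)$ is discrete, so it contains the lattice with finite index. Hence some iterate of $f$ has a lift $\tilde f$ acting trivially on $\Omega$. This lift commutes with $\Gamma$, because $K=1$. Replacing $f$ by that iterate, we get $f(x)=\varphi_{\tau(x)}(x)$ with $\tau$ smooth. A zero of $\tau$ would be a fixed point with $u_1=1$. So $\tau>0$, after reversing time if necessary. This is (C3).

### Product type

Now $\rho_u,\rho_s$ take values in the orientation-preserving affine group of the line. Let $\chi_u,\chi_s:\Gamma\to\mathbb R_{>0}$ be their linear parts. By (i), $\rho_u(\Gamma)$ has no fixed point. So it is abelian only if $\chi_u$ is trivial, and likewise for $s$.

Let $\operatorname{diag}(\mu_u,\mu_s)$ be the linear part of $\rho(\tilde f)$. When both characters are trivial, $d\xi$ and $d\eta$ descend to $M$. Then $u_n\asymp\mu_u^n$ and $s_n\asymp\mu_s^n$, so $\mu_s<1<\mu_u$. In that case we put the origin at the fixed point of $\rho(\tilde f)$.

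If $K\ne1$, then both characters are trivial by (iii), and we obtain (C2). Assume from now on that $K=1$.

*Both characters are trivial.* Then $\Gamma$ is abelian, so $\Gamma\cong\mathbb Z^3$ by asphericity. Extend $\rho$ to a linear map $\Gamma\otimes\mathbb R\to\mathbb R^2$. It is onto, because the translates of a compact set cover $\Omega$. Let $e_c$ span its kernel.

Lemma 5 identifies $M$ with $\mathbb T^3$, and $\pi$ with this linear map. Then $f(x)=Ax+\tau(x)e_c$, where $A=f_*$ has eigenvalues $\mu_s,\mu_c,\mu_u$ and $Ae_c=\mu_ce_c$ with $\mu_c>0$.

If $\mu_c>1$, long center segments grow at rate $\mu_c$, so domination gives $\mu_c<\mu_u$. Similarly $\mu_c>\mu_s$. If $\mu_c=1$, the direction $e_c$ would be rational, contradicting $K=1$. This is (C1).

*Exactly one character, say $\chi_u$, is nontrivial.* Then $[\Gamma,\Gamma]$ is a nontrivial group of translations in $\xi$. It is invariant under a nontrivial dilation, so it is not cyclic. It acts freely and properly on each $cu$-leaf of $\tilde M$, which is a plane. Open surfaces have free fundamental groups, so the quotient is compact. This contradicts [RRU2].

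*Both characters are nontrivial.* A group is not a union of two proper subgroups, so some $\gamma$ has $\chi_u(\gamma)\neq1$ and $\chi_s(\gamma)\ne1$. It fixes a point of $\Omega$. By (ii), the translation subgroup $T\supset[\Gamma,\Gamma]\neq1$ is discrete. It is invariant under the linear part of $\gamma$, so it has rank two.

The positive diagonal matrices preserving $T$ form an infinite cyclic group. Hence $\Gamma=T\rtimes_B\mathbb Z$ with $B$ hyperbolic. By Lemma 5, the center foliation is smoothly the orbit foliation of the suspension of $B$.

Some iterate of $f$ has a lift acting on $\Omega$ as a translation, by a vector $w$. Since it normalizes $\Gamma$, we have $(B-I)w\in T$, so a multiple of $w$ lies in $T$. A further iterate thus has a lift acting trivially on $\Omega$. We obtain (C3) as in the skew case. ∎

We record one consequence for later use.

**Lemma 6.** *Suppose all three bundles are smooth and we are in case (C2) or the suspension case of (C3). Let $X_u\in E^u$ and $X_s\in E^s$ be the lifts to $\tilde M$ of $\partial_\xi$ and $\partial_\eta$. These fields are complete. The field $Z=[X_s,X_u]$ is tangent to $E^c$, is $\hat\Gamma$-invariant, and commutes with $X_s$ and $X_u$.*

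*Proof.* Completeness holds because $\xi$ maps each unstable leaf diffeomorphically onto $\mathbb R$, and likewise for $\eta$ and stable leaves. The fields $Z$, $[X_s,Z]$ and $[X_u,Z]$ project to zero, so they are tangent to $E^c$. Each element of $\hat\Gamma$ multiplies $X_s$ and $X_u$ by reciprocal constants, so it preserves $Z$. Therefore $X_s\mapsto[X_s,Z]$ defines a continuous $f$-invariant section of $\operatorname{Hom}(E^s,E^c)$ on $M$. It vanishes by (2.2). The same argument applies to $X_u$. ∎

## 6. Theorem B: the contact case

Assume that $E^s,E^u$ are smooth and $\Lambda=\emptyset$. Applying (2.2) to $h$ gives
$$c_n\asymp s_nu_n,\qquad J_n\asymp c_n^2.\tag{6.1}$$
We prove that $E^{cs}$ and $E^{cu}$ are smooth, and then apply Theorem C.

**Step 1: flatness.** We use Cartan's theory of pairs of line fields with contact sum; see [ČS] and [M, §2]. Such a pair has two natural curvature tensors. They are sections of
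$$(E^{s*})^{\otimes3}\otimes E^{u*}\qquad\text{and}\qquad E^{s*}\otimes(E^{u*})^{\otimes3}.$$
If both vanish, the pair is locally isomorphic to the space of pointed lines in $\mathbb{RP}^2$. The local automorphisms of this model are induced by $PGL(3,\mathbb R)$.

The first tensor is bounded by $Cs_n^3u_n\asymp s_n^2J_n^{1/2}$, so it vanishes by (2.1). The second vanishes by symmetry.

We thus have charts $(x,y,p)$, recording a point $(x,y)$ and a line of slope $p$ through it, in which
$$E^s=\mathbb R\partial_p,\qquad E^u=\mathbb R(\partial_x+p\partial_y).$$
The changes of charts and the map $f$ are projective. Near the origin of a chart, $E^{cs}=\ker(dx-w\,dy)$ for a continuous function $w$.

**Step 2: $w$ solves Burgers' equation.** Let $E\supset E^s$ be a smooth plane field. At each point it determines a projective line through $(x,y)$, namely the one with direction $E/E^s$. The derivative of this line along a vector of $E$ is an infinitesimal rotation about $(x,y)$. This defines a tensor
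$$\mathrm{II}_E\in E^*\otimes(E/E^s)^*\otimes TM/E,$$
which is natural under projective maps. If $E=\ker(dx-v\,dy)$, its components are $v_p$ and $v_y+vv_x$.

Choose such a field $E_0$ transverse to $E^u$, and put $E_n=Df^{-n}E_0$. Then $E_n\to E^{cs}$ uniformly, and $\mathrm{II}_{E_n}=f^{n*}\mathrm{II}_{E_0}$. The fields $E_n$ are uniformly transverse to $E^u$. So $Df^n$ has norm $O(c_n)$ on $E_n$, and norm comparable to $u_n$ on $TM/E_n$. Therefore
$$\int_M|\mathrm{II}_{E_n}|\le C\int_Mc_n^2/u_n\le C\kappa^n.$$
Passing to the limit, $w_p=0$ and $w_y+(w^2/2)_x=0$ in the sense of distributions.

**Step 3: $w$ is Lipschitz.** We recall Dafermos's argument [D]. The form $w\,dx-\frac12w^2dy$ is weakly closed, so locally it equals $dU$ for a $C^1$ function $U$. Let $x=\gamma(y)$ be any solution of $\gamma'=w(\gamma,y)$. Then
$$\frac d{dy}\big[U(\gamma+\varepsilon,y)-U(\gamma,y)\big]=-\tfrac12\big(w(\gamma+\varepsilon,y)-w(\gamma,y)\big)^2\le0.$$
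Divide the bracket by $\varepsilon$ and let $\varepsilon\to0$ from each side. It follows that $w(\gamma(y),y)$ is both nonincreasing and nondecreasing.

So $w$ is constant on each segment
$$x=x_0+w(x_0,y_0)(y-y_0),\qquad|y-y_0|\le\delta,$$
where $\delta>0$ is locally uniform. Two such segments with different slopes cannot meet. Hence $|w(x_1,y)-w(x_2,y)|\le|x_1-x_2|/\delta$. Together with constancy along the segments, this shows that $E^{cs}$ is Lipschitz.

**Step 4: $w$ is smooth.** The affine parameter on an unstable leaf is a projective parameter in the charts. Indeed, the Schwarzian derivative comparing the two is a bounded invariant section of $(E^{u*})^{\otimes2}$, so it vanishes.

For $z\in M$ we may therefore develop a neighbourhood of $W^u(z)$ so that $\Phi_z(t)=(t,0,0)$ for all $t$, and so that $dy$ has norm one on $T_zM/E^{su}$. Put
$$m_z(t)=w(t,0),\qquad\delta_r(z)=\frac{|m_z(r)-2m_z(0)+m_z(-r)|}{r}.$$
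In such charts at $z$ and $f^nz$, the map $f^n$ is induced by
$$(x,y)\mapsto\frac{(\lambda x+\beta y,\ cy)}{1+\gamma y},\qquad\lambda=u_n(z),\quad|c|\asymp c_n(z),$$
for some constants $\beta,\gamma$. It follows that
$$m_{f^nz}(\lambda t)=\big(\lambda m_z(t)+\beta-\gamma\lambda t\big)/c.$$
For $n=0$ we have $\lambda=|c|=1$, so $\delta_r$ is a well-defined continuous function. For negative iterates we obtain
$$\delta_r(z)\le Cc_{-n}(z)\,\delta_{ru_{-n}(z)}(f^{-n}z).$$

Fix $r>0$ and put $\delta_n^*=\sup\{\delta_{r'}:0<r'\le Cr\kappa^n\}$. These functions are uniformly bounded by Step 3. They tend to zero almost everywhere by Rademacher's theorem. By (6.1) and a change of variables,
$$\int\delta_r^2\le C\int J_{-n}\,(\delta_n^*\circ f^{-n})^2=C\int(\delta_n^*)^2\longrightarrow0.$$
Thus $\delta_r\equiv0$ for every $r$. Applying this at all points of a leaf shows that $m_z$ is affine, say $m_z(t)=k_1t+k_0$. Since $w$ is constant on the segments of Step 3,
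$$w(x,y)=\frac{k_1x+k_0}{1+k_1y}$$
near the origin. So $E^{cs}$ is smooth. By symmetry, so is $E^{cu}$.

**Step 5: conclusion.** Apply Theorem C.

In case (C1), (6.1) gives $J_n\asymp(\mu_s\mu_u)^{2n}=\mu_c^{-2n}$. This is impossible, since $\int J_n$ is constant.

In case (C2), the fields $X_s,X_u,Z$ of Lemma 6 descend to $M$. They form a frame, since $h\ne0$, and they span a Heisenberg algebra. Thus $M$ is a Heisenberg nilmanifold. The map $f$ multiplies the three fields by constants, so it is affine. This is type (2).

In case (C3), take the lift $\tilde f$ that acts trivially on $\Omega$. Let $X_u\in E^u$ and $X_s\in E^s$ lift $\partial_\xi,\partial_\eta$, and put $Z=[X_s,X_u]$. This field is tangent to the center, nowhere zero, and $\tilde f$-invariant.

On the fibre over $q$, the map $\tilde f$ has no fixed point. So $Z$ is complete there, and $\tilde f$ is its time-$T(q)$ map, for a smooth nonvanishing function $T$. Deck transformations commute with $\tilde f$, and they multiply $Z$ by functions constant on fibres. Hence they preserve $R=(T\circ\pi)Z$.

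Thus $f$ is the time-one map of a smooth flow on $M$. This flow commutes with $f$, so it preserves $E^s$ and $E^u$ and is Anosov. Its strong bundles are smooth with contact sum. By [G1], $f$ is of type (3).

## 7. Theorem B: laminations without compact leaves

Assume that $E^s,E^u$ are smooth, and that $\Lambda$ is nonempty and has no compact leaf. We prove that $f$ is of type (1).

**Step 1: there are leaves of product type.** Let $\Lambda_p$ be their union. By Lemma 4, $x\in\Lambda_p$ exactly when $\mathcal N$ vanishes on the positive unit stable arc starting at $x$. So $\Lambda_p$ is closed and invariant.

For $x$ in the universal cover of a skew leaf, define $x'$ by
$$\xi(x')=a(x)+1,\qquad a(x')=\xi(x).$$
This does not depend on the choice of $\xi$. It therefore defines a map of $\Lambda\setminus\Lambda_p$ that commutes with $f$.

The points $\xi(x),\xi(x')$ project to distinct points $p,p'$ of $\mathbb{RP}^1$. The projectively invariant form $dp\,dp'/(p-p')^2$ gives a nondegenerate pairing of $E^u_x$ with $E^u_{x'}$. Its norm $\omega(x)>0$ satisfies
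$$\omega(f^nx)\,u_n(x)\,u_n(x')=\omega(x).$$
Hence $\omega(f^nx)\to0$.

The function $\omega$ is continuous on $\Lambda\setminus\Lambda_p$. To see this, normalize $\xi$ by prescribing $\xi\circ\Phi_x$. We reach $x'$ by going to $\Phi_x(1)$, then along the stable leaf until $a=\xi(x)$, and then along the unstable leaf until $\xi=a(x)+1$. Along bounded paths, $\xi$, $d\xi$ and $a$ depend continuously on the path and its initial point. Each stopping point is determined by a strictly monotone function, so it also varies continuously.

Consequently no recurrent point of $f|_\Lambda$ lies in a skew leaf. So $\Lambda_p\ne\emptyset$.

**Step 2: product leaves have trivial linear holonomy.** Let $\gamma$ be a deck transformation of a product leaf. It acts on $\mathbb R^2$ by an increasing affine map in each coordinate. A multiplier different from $1$ would produce a closed stable or unstable leaf in $M$. So $\gamma$ is a translation.

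Join $x$ to $\gamma^kx$ by an unstable arc followed by a stable arc. The first has affine length $O(|k|)$, so its length is polynomially bounded in $|k|$ by Lemma 1. The second has $\eta$-increment $O(|k|)$. Its length in the normalized affine parameter at its initial point differs from this increment by a constant times the derivative of unstable holonomy along the first arc. By both parts of Lemma 1, its length is also polynomially bounded.

Along the leaves of $\Lambda$, the bundle $TM/E^{su}$ carries the Bott connection $\nabla_XY=[X,Y]\bmod E^{su}$. This connection is $f$-invariant, and its parallel transport is the linear holonomy of the lamination. By Lemma 1, the linear holonomy of $\gamma^k$ is polynomially bounded for $k\in\mathbb Z$. So the linear holonomy of $\gamma$ is $1$.

**Step 3: $\Lambda=M$ is a minimal foliation by planes.** Let $\Lambda_0\subset\Lambda_p$ be a minimal sublamination. It is not a compact leaf, so it is either all of $M$ or transversally a Cantor set.

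By Proposition 2, its holonomy is the restriction of a compactly generated pseudogroup of smooth local diffeomorphisms. Sacksteder's theorem ([S]; see [N, §3.2]) says that such a pseudogroup has a hyperbolic fixed point in any Cantor minimal set. Step 2 excludes this. So $\Lambda_0=M$.

A minimal smooth codimension-one foliation has either a loop with hyperbolic holonomy or a transverse invariant measure [DK]. So there is a transverse invariant measure. It has full support and no atoms. Integrating it gives a continuous function $t:\tilde M\to\mathbb R$, constant on leaves and increasing transversally, with
$$t\circ\gamma=t+\chi(\gamma)$$
for a homomorphism $\chi:\Gamma\to\mathbb R$.

Reparametrizing a transverse flow by the measure gives a homeomorphism $\tilde M\cong t^{-1}(0)\times\mathbb R$. Thus the level sets of $t$ are single leaves, $M$ is aspherical, and every leaf in $M$ has fundamental group $\ker\chi$. By minimality, $\chi(\Gamma)$ is dense. The map induced by $\tilde f$ on $\mathbb R$ normalizes this group of translations, so
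$$t\circ\tilde f=\mu_ct+\mathrm{const}\qquad\text{for some }\mu_c>0.$$
In particular, $\ker\chi$ is normal in $\hat\Gamma$.

The leaves are noncompact quotients of $\mathbb R^2$ by translations, so $\ker\chi$ is generated by a single element $\gamma$. Define $v(x)\in E^u_x$ by $d\xi(v(x))=\xi(\gamma x)-\xi(x)$, using an affine coordinate on the leaf of $x$. This field is continuous and $\hat\Gamma$-invariant up to sign. So it is bounded, and uniform expansion forces $v=0$. The same holds in the stable direction. Hence $\gamma=1$, the map $\chi$ is injective, and $\Gamma\cong\mathbb Z^3$.

**Step 4: $t$ is smooth and $f$ is Anosov.** Let $A$ be the action of $f$ on $\Gamma$, so that $\chi A=\mu_c\chi$. Since $\Gamma$ is abelian, $A$ has an eigenvalue of modulus greater than one [BI]. In particular $A\neq I$, so $\mu_c\ne1$.

The three-dimensional rational space $\chi(\mathbb Q^3)$ is a vector space over $\mathbb Q(\mu_c)$, and $\mu_c$ is an algebraic unit. It follows that $\mu_c$ is cubic, that $A$ is irreducible over $\mathbb Q$, and that ratios of nonzero values of $\chi$ are algebraic.

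Let $\gamma_1,\gamma_2$ be independent elements of $\Gamma$. The leaf space of $\tilde M$ modulo $\gamma_1$ is a smooth circle. On it, $t$ conjugates the smooth diffeomorphism $\gamma_2$ to a rotation. The rotation number is algebraic and irrational, hence Diophantine. By the Herman–Yoccoz theorem [Y], the conjugacy is a smooth diffeomorphism. Thus $t$ is a smooth submersion, and $c_n\asymp\mu_c^n$.

Replacing $f$ by its inverse if necessary, assume $\mu_c>1$. Then $f$ is a codimension-one Anosov diffeomorphism. By the Franks–Newhouse theorem [Ne], there is a bi-Hölder conjugacy $H:M\to\mathbb T^3$ from $f$ to $A$.

On $\tilde M$, the function $t-\chi\circ H$ is periodic. Composing with $\tilde f$ multiplies its oscillation by $\mu_c$, so it is constant. Write the kernel of $\chi$ in $\mathbb R^3$ as $\mathbb Re_s\oplus\mathbb Re_u$, with $e_s$ a contracting and $e_u$ an expanding eigenvector. The map $H$ preserves stable manifolds, two-dimensional unstable manifolds, and $su$-leaves. So it sends $W^s$ and $W^u$ to the lines in the directions $e_s$ and $e_u$.

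**Step 5: the other two exponents are constant.** Use $H$ to identify $M$ with $\mathbb T^3$, and put $\phi=\log u_1$. This is a Hölder function. Write $\Delta_vF(x)=F(x+v)-F(x)$.

On each lifted leaf, $\psi=\log|\partial_\xi|$ is defined up to an additive constant. So $\Theta_v=\Delta_v\psi$ is a well-defined continuous function on $\mathbb T^3$ for $v\in\mathbb Re_s\cup\mathbb Re_u$. It tends to zero uniformly as $v\to0$. Since $f$ is affine in the leafwise coordinates,
$$\Theta_{Av}\circ A-\Theta_v=\Delta_v\phi.$$
For $v\in\mathbb Re_s$ and $w\in\mathbb Re_u$, iteration gives the uniformly convergent series
$$\Theta_v=-\sum_{n\ge0}\Delta_v(\phi\circ A^n),\qquad\Theta_w=\sum_{n<0}\Delta_w(\phi\circ A^n).$$
The identity $\Delta_w\Theta_v=\Delta_v\Theta_w$ becomes
$$\sum_{n\in\mathbb Z}\Delta_v\Delta_w(\phi\circ A^n)=0.$$

For $k\in\mathbb Z^3\setminus\{0\}$, irreducibility lets us choose $v,w$ with $k\cdot v,\ k\cdot w\notin\mathbb Z$. Taking Fourier coefficients, we obtain
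$$\sum_{n\in\mathbb Z}\int(\phi\circ A^n)\,g=0$$
for every trigonometric polynomial $g$ of mean zero. By exponential decay of correlations, the left side is continuous in $g$ for every Hölder norm. Approximating in a norm of smaller exponent, we may take $g=\phi-\int\phi$.

So $\phi$ has zero asymptotic variance, and is therefore cohomologous to a constant [PP, Proposition 4.12]. Since $\log u_1$ is smooth on $M$, the transfer function is smooth on $M$ [LMM]. The same reasoning applies to $\log s_1$. After rescaling, we have smooth fields $X_s,X_u$ spanning $E^s,E^u$, and constants $\nu_s,\nu_u$, with $f_*X_s=\nu_sX_s$ and $f_*X_u=\nu_uX_u$.

**Step 6: $H$ is smooth.** Let $\varphi^u$ now be the flow of the rescaled field $X_u$, and write
$$H(\varphi^u_Tx)=H(x)+F(x,T)e_u.$$
This flow is conjugate to a continuous time change of an irrational linear flow, so it is uniquely ergodic. Hence $F(x,T)/T$ converges uniformly to a constant $\bar F\ne0$ as $T\to\infty$.

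If $Ae_u=\mu_ue_u$, then $F(f^nx,\nu_u^nT)=\mu_u^nF(x,T)$. Letting $n\to\infty$ gives $\nu_u=\mu_u$ and $F(x,T)=\bar FT$. Thus $X_uH$ is a nonzero constant multiple of $e_u$. Likewise, $X_sH$ is a nonzero constant multiple of $e_s$.

In eigencoordinates, write the lift of $H$ as $(H_s,H_u,t)$. Approximate $H_s,H_u$ in the leafwise $C^1$ topology by smooth functions with the same equivariance. Together with $t$, they define a local diffeomorphism $H_0:M\to\mathbb T^3$. It induces an isomorphism on $\pi_1$, so it is a diffeomorphism. It sends $E^{su}$ to $\ker\chi$.

The periodic map $H\circ H_0^{-1}-\mathrm{id}$ therefore has a smooth derivative in the direction $e_s$. Liouville's inequality gives $|k\cdot e_s|\ge c|k|^{-2}$ for $k\in\mathbb Z^3\setminus\{0\}$. So the Fourier coefficients of this map decay rapidly, and $H$ is smooth. Its derivative is invertible, by the formulas for $X_sH,X_uH$ and because $dt\ne0$.

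Thus $f$ is of type (1). This completes the proof of Theorem B. ∎

## 8. Proof of Theorem A

Assume that all three bundles are smooth. By Theorem B, we may assume that there is an $su$-torus $S$. We use Theorem C and the notation of §5.

**Step 1: topology.** Let $\tilde S$ be a connected lift of $S$. The set $\pi(\tilde S)$ is a union of full horizontal slices of $\Omega$, and also of full vertical slices. So it equals $\Omega$.

Thus $S$ is a compact transversal meeting every center orbit. It is therefore a global cross-section. In particular, $\Gamma_0=\pi_1(S)\cong\mathbb Z^2$ is normal in $\Gamma$ with quotient $\mathbb Z$. The tori $f^{\pm1}(S)$ equal $S$ or lie in $M\setminus S\cong S\times(0,1)$. So $\Gamma_0$ is normal in $\hat\Gamma$.

This excludes (C1), since a hyperbolic automorphism of $\mathbb Z^3$ preserves no subgroup of rank two. It also excludes the quasi-Fuchsian case, since $\Gamma$ is solvable. So Lemma 6 applies.

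On each lift of $S$, the complete fields $X_s,X_u$ commute. Hence $\pi$ maps that lift diffeomorphically onto $\mathbb R^2$. There are no closed stable or unstable leaves, so $\Gamma_0$ acts on $\mathbb R^2$ as a lattice of translations. The lifts of $S$ divide $\tilde M$ into slabs that are compact modulo $\Gamma_0$.

**Step 2: $E^{su}$ is integrable.** For $v=(v_1,v_2)\in\Gamma_0$, put
$$g_v=v^{-1}\circ\exp(v_1X_u+v_2X_s).$$
This map preserves each center leaf, and it fixes each lift of $S$ pointwise. By Lemma 6, the commutator of $g_v$ and $g_w$ is $\exp(\pm\det(v,w)Z)$, which commutes with all these maps.

So the $g_v$ generate a nilpotent group of smooth diffeomorphisms of each compact center interval between consecutive lifts of $S$. Such a group is abelian, by Plante and Thurston [PT]. A nonzero time of the flow of $Z$ is therefore the identity on each interval. This forces $Z=0$.

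Consequently $\tilde M\cong\mathbb R^2\times\mathbb R$ smoothly, where the second factor is the space of $su$-leaves. The group $\hat\Gamma$ acts by product maps.

**Step 3: $\Gamma_0$ acts trivially on the second factor.** It fixes the points corresponding to the lifts of $S$. Let $(t_0,t_1)$ be a component of the complement of its common fixed set. This interval is bounded.

We use the theorems of Kopell and Szekeres; see [N, §4.1]. Each $v\in\Gamma_0$ acts on $(t_0,t_1)$ either trivially or without fixed points. It is the time-one map of a unique $C^1$ vector field $Y_v$ on $[t_0,t_1)$, and $v\mapsto Y_v$ is additive. Put $Y_v=0$ on the common fixed set.

We claim that $Y_v$ is bounded on the compact interval between two consecutive lifts of $S$. Let $t'$ be the image of $t$ under the time-$r$ map of $Y_v$, with $0\le r\le1$. Let $n\to\pm\infty$, with the sign chosen so that $v^nt\to t_0$. Then
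$$\frac{Y_v(t')}{Y_v(t)}=Dv(t_0)^r\,\lim_n\frac{Dv^n(t)}{Dv^n(t')}.$$
The iterates of the interval between $t$ and $t'$ have disjoint interiors. So this ratio is bounded above and below in terms of the supremum and the total variation of $\log Dv$, independently of the component. By the mean value theorem, $Y_v(t')=v(t)-t$ for some such $t'$. This proves the claim.

Extend $v\mapsto Y_v$ linearly to $\Gamma_0\otimes\mathbb R=\mathbb R^2$. This gives a section $Y$ of $\operatorname{Hom}(E^{su},E^c)$ on $\tilde M$. By uniqueness of the fields $Y_v$, it is $\hat\Gamma$-invariant. So it descends to a bounded $f$-invariant section on $M$, which vanishes by (2.2). Hence $\Gamma_0$ acts trivially on the second factor.

**Step 4: normal forms.** In case (C2), the subgroup $\Gamma_0\times K$ has finite index in $\Gamma$ and is normalized by $\tilde f$. The corresponding cover is $(\mathbb R^2/\Gamma_0)\times(\mathbb R/K)$, on which $f$ lifts to a product $A\times g$. This is type (4).

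In the suspension case, choose $\gamma_0\in\Gamma$ generating $\Gamma/\Gamma_0$. It acts on $\mathbb R^2$ by a hyperbolic affine map, and on $\mathbb R$ without fixed points. Choose smooth product coordinates, affine on $\mathbb R^2$, in which $\gamma_0(z,t)=(Bz,t+1)$.

The lift $\tilde f$ from §5 acts trivially on $\mathbb R^2$, commutes with $\gamma_0$, and has no fixed points. So $\tilde f(z,t)=(z,g(t))$, with $g$ as in type (5). ∎

## References

[AM] S. Allout, K. Moghaddamfar, *On partially hyperbolic diffeomorphisms in dimension three via a notion of autonomous dynamics*, arXiv:2110.01735.

[BGP] C. Bonatti, A. Gogolev, R. Potrie, *Anomalous partially hyperbolic diffeomorphisms II: stably ergodic examples*, Invent. Math. 206 (2016).

[BI] D. Burago, S. Ivanov, *Partially hyperbolic diffeomorphisms of 3-manifolds with abelian fundamental groups*, J. Mod. Dyn. 2 (2008).

[ČS] A. Čap, J. Slovák, *Parabolic Geometries I*, Amer. Math. Soc., 2009.

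[CPR] P. D. Carrasco, E. Pujals, F. Rodriguez-Hertz, *Classification of partially hyperbolic diffeomorphisms under some rigid conditions*, arXiv:1903.09264.

[D] C. Dafermos, *Continuous solutions for balance laws*, Ric. Mat. 55 (2006).

[DK] B. Deroin, V. Kleptsyn, *Random conformal dynamical systems*, Geom. Funct. Anal. 17 (2007).

[FP] S. Fenley, R. Potrie, *Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3*, arXiv:2510.15176.

[G1] É. Ghys, *Flots d'Anosov dont les feuilletages stables sont différentiables*, Ann. Sci. ÉNS 20 (1987).

[G2] É. Ghys, *Déformations de flots d'Anosov et de groupes fuchsiens*, Ann. Inst. Fourier 42 (1992).

[G3] É. Ghys, *Rigidité différentiable des groupes fuchsiens*, Publ. Math. IHÉS 78 (1993).

[KK] B. Kalinin, A. Katok, *Measure rigidity beyond uniform hyperbolicity: invariant measures for Cartan actions on tori*, J. Mod. Dyn. 1 (2007).

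[LMM] R. de la Llave, J. M. Marco, R. Moriyón, *Canonical perturbation theory of Anosov systems and regularity results for the Livšic cohomology equation*, Ann. of Math. 123 (1986).

[LXZ] M. Leguil, D. Xu, J. Zhang, *Extremal distributions of partially hyperbolic systems: the Lipschitz threshold*, arXiv:2604.01100.

[M] M. Mion-Mouton, *Partially hyperbolic diffeomorphisms and Lagrangian contact structures*, arXiv:2002.10720.

[N] A. Navas, *Groups of Circle Diffeomorphisms*, Univ. of Chicago Press, 2011.

[Ne] S. Newhouse, *On codimension one Anosov diffeomorphisms*, Amer. J. Math. 92 (1970).

[PP] W. Parry, M. Pollicott, *Zeta functions and the periodic orbit structure of hyperbolic dynamics*, Astérisque 187–188 (1990).

[PT] J. Plante, W. Thurston, *Polynomial growth in holonomy groups of foliations*, Comment. Math. Helv. 51 (1976).

[RRU1] F. Rodriguez Hertz, J. Rodriguez Hertz, R. Ures, *Tori with hyperbolic dynamics in 3-manifolds*, J. Mod. Dyn. 5 (2011).

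[RRU2] F. Rodriguez Hertz, J. Rodriguez Hertz, R. Ures, *Center-unstable foliations do not have compact leaves*, Math. Res. Lett. 23 (2016).

[S] R. Sacksteder, *Foliations and pseudogroups*, Amer. J. Math. 87 (1965).

[Y] J.-C. Yoccoz, *Conjugaison différentiable des difféomorphismes du cercle dont le nombre de rotation vérifie une condition diophantienne*, Ann. Sci. ÉNS 17 (1984).
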